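\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}

\begin{document}

\begin{abstract}
We study collisions of solitary waves for the focusing energy-critical Schr\"odinger equation
$$iu_t+\Delta u+|u|^{\frac45}u=0\qquad\text{on }\R^7.$$
For any finite family of ground state solitons with distinct velocities, we construct a solution that converges to their sum as $t\to+\infty$. We show that a solution which behaves in this way, with two or more solitons, is never asymptotic to a sum of solitons with distinct velocities as $t\to-\infty$. The number, scales, phases, positions and relative speeds of the solitons are arbitrary, and convergence is assumed only in the energy space, with no rate. The obstruction lies in the tail of the ground state, which is a zero energy eigenfunction with a nonvanishing moment.
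\end{abstract}

\title[Inelasticity of soliton collisions]{\textit{Inelasticity of soliton collisions for the energy-critical Schr\"odinger equation in dimension seven}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The focusing energy-critical Schr\"odinger equation on $\R^7$,
\begin{equation}\label{nls}
iu_t+\Delta u+f(u)=0,\qquad f(u)=|u|^{\frac45}u,
\end{equation}
has the stationary solution $W(x)=35^{5/4}(1+|x|^2)^{-5/2}$, called the ground state. Writing $g_\lambda(x)=\lambda^{-5/2}g(x/\lambda)$, the symmetries of \eqref{nls} generate the solitary waves
\begin{equation}\label{soliton}
S(t,x)=e^{i\gamma}e^{i\xi\cdot x-i|\xi|^2t}\,W_\lambda(x-y-2\xi t),
\end{equation}
which travel with velocity $2\xi$. A collision of several such waves is elastic if a sum of solitary waves comes out of it, with nothing lost to radiation.

Collisions are elastic for the integrable cubic equation on the line \cite{ZS}. They are expected to be inelastic for non-integrable models, but this has been proved in few cases. Martel and Merle \cite{MMkdv} and Mu\~noz \cite{Mu} treated generalized KdV equations when one soliton is much smaller than the other. Perelman \cite{Pe} studied a similar regime for one-dimensional Schr\"odinger equations. For equivariant wave maps and radial wave equations, inelasticity of the interaction of concentric bubbles is established in \cite{JL,DKM}.

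The result closest to ours is that of Martel and Merle \cite{MMinel} on the energy-critical wave equation in dimension five. For a large set of parameters, they show that a two-soliton of the kind constructed in \cite{MMwave} is not a two-soliton in the opposite time direction. Their proof uses finite speed of propagation and channels of energy, and neither is available for \eqref{nls}. We know of no corresponding result for a nonlinear Schr\"odinger equation outside a perturbative regime.

For the energy-critical Schr\"odinger equation, the dynamics below, at and slightly above the energy of $W$ are studied in \cite{KM,KV,DM,LZ,NR}. Solutions made of two concentric bubbles are constructed in \cite{Je,JLX}. Multi-solitons with distinct velocities are known for energy-subcritical powers \cite{Me,MMnls,CMM}, where the solitons decay exponentially. Our goal is to construct them for \eqref{nls} and to decide whether their collisions can be elastic.

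\begin{defin}\label{def:multi}
A solution $u$ of \eqref{nls} is a $K$-soliton at $+\infty$ if there are $\lambda_1,\dots,\lambda_K>0$, distinct $\xi_1,\dots,\xi_K\in\R^7$, and continuous functions $\theta_j(t)$, $y_j(t)$ with $y_j(t)/t\to2\xi_j$, such that
$$
\lim_{t\to+\infty}\Big\|u(t)-\sum_{j=1}^Ke^{i\theta_j(t)+i\xi_j\cdot(x-y_j(t))}W_{\lambda_j}(x-y_j(t))\Big\|_{\dot H^1}=0.
$$
It is a $K$-soliton at $-\infty$ if the solution $\overline{u(-t)}$ is a $K$-soliton at $+\infty$. We say multi-soliton when $K\geq1$ is not specified.
\end{defin}

We prove the following.

\begin{theorem}\label{thm:main}
If a solution of \eqref{nls} is a $K$-soliton at $+\infty$ with $K\geq2$, then it is not a multi-soliton at $-\infty$.
\end{theorem}

\begin{theorem}\label{thm:rate}
Multi-solitons of \eqref{nls} have the following properties.
\begin{enumerate}
\item\label{part1} If $u$ is a $K$-soliton at $+\infty$, defined for $t\geq T\geq0$, then there are solitary waves $S_1,\dots,S_K$ with distinct velocities such that $\eps=u-\sum S_j$ satisfies, for $t\geq T$,
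\begin{equation}\label{rates}
\|\nabla\eps(t)\|_2\les\la t\ra^{-3},\qquad\|\eps(t)\|_2\les\la t\ra^{-2},\qquad\|\la x\ra\eps(t)\|_2\les\la t\ra^{-1}.
\end{equation}
\item\label{part2} For any solitary waves $S_1,\dots,S_K$ with distinct velocities, there is a solution, defined for large $t$, that satisfies \eqref{rates}.
\end{enumerate}
\end{theorem}

In particular, suppose a solution from part (\ref{part2}) with $K\geq2$ is global, and splits as $t\to-\infty$ into solitons with distinct velocities and a free wave. Then the free wave is not zero.

The proof has a parallel in the work of Goldberg and Green \cite{GG} on operators $-\Delta+V$ with an eigenvalue at zero energy. They show that the slowest part of the evolution is determined by the moment $\int V\psi\,dx$ of the eigenfunctions, which is a multiple of the coefficient of $|x|^{2-n}$ in $\psi$. They control the rest by subtracting Taylor polynomials, at the cost of spatial weights. When enough moments vanish, the eigenvalue no longer affects the decay.

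Both alternatives occur here. The translation modes $\partial_kW$ are zero energy eigenfunctions with vanishing moment. Their extra decay makes the momentum a bounded functional on a weighted space, which we use to control the velocities. The function $W$ is a zero energy eigenfunction of $-\Delta-W^{4/5}$ whose moment does not vanish, and its tail $c|x|^{-5}$ records the collision.

To see why, consider a soliton passing at distance $d$ from a point of this tail. It acts as a potential of size $d^{-4}$ for a time of order $d$, so it turns the phase of the tail by about $d^{-3}$, always in the same sense. We detect this by pairing the solution with $\varphi(x/R)$, where $\varphi$ vanishes near the origin. In frequency, this discards the Taylor polynomial at the velocity of the soliton. Sources with a finite first moment then contribute $o(R^{-1})$, while the phase shift contributes a nonzero multiple of $R^{-1}$.

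We do not treat other dimensions. For $n\leq4$ the moving solitons have infinite energy. For $n=5,6$ one has $xW\notin L^2$, which obstructs our modulation of the velocities. For $n\geq8$ the single power of $\la x\ra$ in \eqref{rates} is not enough for \eqref{junk} below. Nor do we treat limits in which two velocities coincide or a scale fails to converge.

We write $\la x\ra=(1+|x|^2)^{1/2}$ and $\la g,h\ra=\operatorname{Re}\int g\bar h\,dx$. For an interval $I$ let
$$\|\eta\|_{X(I)}=\|\nabla\eta\|_{L^\infty(I;L^2)}+\|\nabla\eta\|_{L^2(I;L^{14/5})}.$$
If $\eta_t=i\Delta\eta+F$ and $t_0\in I$, the Strichartz estimates \cite{KT} give
\begin{equation}\label{str}
\|\eta\|_{X(I)}\les\|\nabla\eta(t_0)\|_2+\|\nabla F\|_{L^2(I;L^{14/9})+L^1(I;L^2)}.
\end{equation}
Equation \eqref{nls} is locally well-posed in $\dot H^1$, with continuous dependence on the data. Solutions lie in $X(I)$ for compact $I$, and they extend past any finite time up to which the $X$ norm is bounded. See \cite{TV} and \cite[Section 1]{KV}.

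The paper is arranged as follows. Section~\ref{sec:res} contains the estimates for the equation linearized at $W$. In Section~\ref{sec:disp} we apply them near a sum of solitons and prove part (\ref{part1}) of Theorem~\ref{thm:rate}. In Section~\ref{sec:tail} we find the leading term of the tail and prove Theorem~\ref{thm:main}. Section~\ref{sec:spec} supplies the spectral lemmas and the construction in part (\ref{part2}). Section~\ref{sec:int} collects the integral estimates used along the way.

\section{Resolvent Estimates Around the Ground State}\label{sec:res}

Let $q=\la x\ra^{-4}$ and $\Lambda=\frac52+x\cdot\nabla$. The linearized equation is $\zeta_t=-i\cL\zeta$, where
$$
\cL=-\Delta-\cV,\qquad\cV\zeta=f'(W)\zeta=q(49\zeta+14\bar\zeta).
$$
Thus $\cL\zeta=L_+\operatorname{Re}\zeta+iL_-\operatorname{Im}\zeta$ with $L_+=-\Delta-63q$ and $L_-=-\Delta-35q$. We use two known facts.

First, as forms on $\dot H^1$, $L_-$ is nonnegative with kernel spanned by $W$, and $L_+$ has Morse index one with kernel spanned by $\Lambda W,\partial_1W,\dots,\partial_7W$. See \cite{Re,BE}.

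Second, there are $e_0>0$ and nonzero radial Schwartz functions $Y_\pm$ with
\begin{equation}\label{Y}
\cL(iY_\pm)=\pm e_0Y_\pm,\qquad iY_-=\overline{iY_+}.
\end{equation}
The functions $iY_\pm$ are the eigenfunctions of \cite[Lemma 5.1]{DM} and \cite[Section 2]{LZ}.

Our orthogonality conditions involve the functions
$$
\cZ=\{iqW,\ q\Lambda W,\ q\partial_kW,\ i\partial_kW\ :\ 1\leq k\leq7\},\qquad\cZ'=\cZ\cup\{Y_+,Y_-\}.
$$
Each $Z\in\cZ'$ satisfies $|\partial^\beta Z|\les\la x\ra^{-6-|\beta|}$. By parity, the pairings of $\cZ$ with
\begin{equation}\label{tangent}
iW,\quad\Lambda W,\quad\partial_kW,\quad ix_kW
\end{equation}
form an invertible diagonal matrix. The functions $Y_\pm$ are orthogonal to all of \eqref{tangent}, because they are radial and lie in the range of $\cL$. As in \cite{GNT}, the conditions for phase and scale are localized because $W$ decays slowly.

Define weighted spaces by $\|\zeta\|_{\cH_-}=\|\la x\ra^{-9/4}\zeta\|_{H^1}$ and $\|F\|_{\cH_+}=\|\la x\ra^{5/4}F\|_{H^1}$. Then $\cV:\cH_-\to\cH_+$ is bounded, and $\la\,\cdot\,,Z\ra$ is bounded on $\cH_-$ for $Z\in\cZ'$. For $m=(\omega,\nu,\mu)\in\R\times\R\times\R^7$ put
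$$
\Phi m=-i\omega W+\nu\Lambda W+\mu\cdot\nabla W\in\cH_+\cap\ker\cL,
$$
and let
$$
\cK F(t)=-\int_t^\infty e^{i(t-s)\Delta}F(s)\,ds.
$$

\begin{lemma}\label{lem:line}
For each $\kappa>0$ there is $C_\kappa$ such that, for $\zeta\in L^2(\R;\cH_-)$ and $m\in L^2(\R;\R^9)$,
$$
\|\zeta\|_{L^2\cH_-}\leq C_\kappa\Big(\|\zeta-\cK(i\cV\zeta+\Phi m)\|_{L^2\cH_-}+\sum_{Z\in\cZ}\|\la\zeta,Z\ra\|_{L^2}\Big)+\kappa\|m\|_{L^2}.
$$
\end{lemma}

\begin{proof}
Take Fourier transforms in time, with kernel $e^{i\tau t}$. Let $A,B$ be the transforms of $\zeta,\bar\zeta$, so that $X_1=\frac12(A+B)$ and $X_2=\frac1{2i}(A-B)$ are those of $\operatorname{Re}\zeta$ and $\operatorname{Im}\zeta$. Keep the name $m$ for its transform, and set
$$\psi_1=\nu\Lambda W+\mu\cdot\nabla W,\qquad\psi_2=-\omega W,\qquad\psi_\pm=\psi_1\pm i\psi_2.$$
With $R_0(z)=(-\Delta-z)^{-1}$, the equation $\zeta=\cK(i\cV\zeta+\Phi m)$ and its conjugate become
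\begin{equation}\label{sys}
\begin{aligned}
A&=R_0(\tau-i0)\big[q(49A+14B)-i\psi_+\big],\\
B&=R_0(-\tau+i0)\big[q(49B+14A)+i\psi_-\big].
\end{aligned}
\end{equation}
The conditions $\la\zeta,Z\ra=0$ become
\begin{equation}\label{cond}
\int X_1q\Lambda W=\int X_1q\partial_kW=\int X_2qW=\int X_2\partial_kW=0.
\end{equation}

By Plancherel's theorem it suffices to prove the corresponding inequality for each $\tau$, with a uniform constant. If this fails, there is a sequence $(\tau,A,B,m)$ with $\|A\|_{\cH_-}+\|B\|_{\cH_-}=1$ and $|m|\leq1/\kappa$, along which the errors in \eqref{sys} and \eqref{cond} tend to zero. By Lemma~\ref{lem:prop}, the resolvents are compact from $\cH_+$ to $\cH_-$, norm continuous in $\tau$, and tend to zero as $|\tau|\to\infty$. So $\tau$ stays bounded, and a subsequence converges to a solution of \eqref{sys}, \eqref{cond} with $(A,B)\neq0$. We show that there is no such solution.

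Suppose $\tau\neq0$. Since $-\Delta\psi_\pm=q(49\psi_\pm+14\psi_\mp)$, we have
$$R_0(\pm\tau\mp i0)\,q(49\psi_\pm+14\psi_\mp)=\psi_\pm\pm\tau R_0(\pm\tau\mp i0)\psi_\pm.$$
Hence $(A',B')=(A,B)-\frac i\tau(\psi_+,\psi_-)$ solves \eqref{sys} with $\psi_\pm$ replaced by zero. We take $\tau>0$, the other sign being symmetric.

Let $g_1=q(49A'+14B')$ and $g_2=q(49B'+14A')$. By Lemma~\ref{lem:prop}, $A'$ and $B'$ lie in $\la x\ra^{6/5}L^2$. The sum $\int A'\bar g_1+\int B'\bar g_2$ is real. Also $B'=R_0(-\tau)g_2\in L^2$, and $\int B'\bar g_2$ is real. Therefore $\operatorname{Im}\int\bar g_1R_0(\tau-i0)g_1=0$, which says that $\hat g_1$ vanishes on the sphere of radius $\sqrt\tau$.

Agmon's theorem \cite[Theorem 3.2]{Ag} states that for such a function, $\la x\ra^sg_1\in L^2$ with $s>\frac12$ implies $\la x\ra^{s-1}R_0(\tau\pm i0)g_1\in L^2$. Taking $s=\frac54$ gives $A'\in L^2$. Now Lemma~\ref{lem:emb}, applied to $A'+B'$ and $A'-B'$, shows that $A'=B'=0$. Thus $X_j=\frac i\tau\psi_j$, and \eqref{cond} forces $m=0$ and $A=B=0$.

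Suppose $\tau=0$. As $\cH_+\subset L^{14/9}$, we have $X_1,X_2\in\dot H^1$, and \eqref{sys} reads
$$L_+X_1=\psi_2,\qquad L_-X_2=-\psi_1.$$
Pair these equations with $\Lambda W$ and $W$ respectively. Since $\int W\Lambda W=-\|W\|_2^2\neq0$, we get $\omega=\nu=0$. From $L_-(x_kW)=-2\partial_kW$ it follows that $X_1\in\ker L_+$ and $X_2=\frac12\mu\cdot xW+cW$. Both vanish by \eqref{cond}.
\end{proof}

On a half-line the hyperbolic modes must be included. We pass from the line to the half-line by means of the conserved energy, a step modeled on \cite{MST}.

\begin{prop}\label{prop:half}
For each $\kappa>0$ there is $C_\kappa$ such that, on any compact interval $I$, for $\zeta$ and $m$ extended by zero outside $I$,
$$
\|\zeta\|_{L^2(I;\cH_-)}\leq C_\kappa\Big(\|\zeta-\cK(i\cV\zeta+\Phi m)\|_{L^2(I;\cH_-)}+\sum_{Z\in\cZ'}\|\la\zeta,Z\ra\|_{L^2(I)}\Big)+\kappa\|m\|_{L^2(I)}.
$$
\end{prop}

\begin{proof}
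Take $I=[0,T]$. Let $\Gamma$ be the quantity in parentheses and $N=\|\zeta\|_{L^2\cH_-}+\|m\|_{L^2}$. Put $\tilde\zeta=\cK(i\cV\zeta+\Phi m)$ and $g=\zeta-\tilde\zeta$. By \eqref{str} and \eqref{embed} below,
$$\|\tilde\zeta\|_{L^2\cH_-}\les\|\tilde\zeta\|_{X(\R)}\les N,$$
so $\Gamma\les N$. The function $\tilde\zeta\in C(\R;H^1)$ vanishes for $t\geq T$, and on $I$ it solves
$$\tilde\zeta_t=-i\cL\tilde\zeta+\Phi m+i\cV g.$$
Since $\cL\Phi m=0$,
$$
\Big|\frac d{dt}\la\cL\tilde\zeta,\tilde\zeta\ra\Big|=2|\la\cL\tilde\zeta,i\cV g\ra|\les\|\nabla\tilde\zeta\|_{14/5}\|g\|_{\cH_-}.
$$
Hence $|\la\cL\tilde\zeta(0),\tilde\zeta(0)\ra|\les N\Gamma$.

For $Z\in\cZ'$, the function $c(t)=\la\tilde\zeta,Z\ra$ satisfies $\|c\|_{L^2(I)}\les\Gamma$, $\|\dot c\|_{L^2(I)}\les N$ and $c(T)=0$. So $c(0)^2\les N\Gamma$. Lemma~\ref{lem:coer} now gives $\|\nabla\tilde\zeta(0)\|_2^2\les N\Gamma$.

For $t<0$ we have $g=-e^{it\Delta}\tilde\zeta(0)$, and $g=0$ for $t>T$. Thus $\|g\|_{L^2(\R;\cH_-)}\les\Gamma+(N\Gamma)^{1/2}$. The claim follows from Lemma~\ref{lem:line}, with a smaller $\kappa$, and Young's inequality.
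\end{proof}

By scaling, the proposition holds with $W_\lambda$ and $Z_\lambda$ in place of $W$ and $Z$, for any fixed $\lambda>0$. We denote the corresponding operators by $\cL_\lambda$, $\cV_\lambda$ and $\Phi_\lambda$, where
$$\Phi_\lambda m=-i\omega W_\lambda+\nu\Lambda W_\lambda+\mu\cdot\nabla W_\lambda.$$

\section{Dispersive estimates near a sum of solitons}\label{sec:disp}

Fix $\lambda_j^0>0$ and distinct $\xi_j^0\in\R^7$ for $1\leq j\leq K$. Constants in this section may depend on them. Given parameters $\sigma_j=(\theta_j,\lambda_j,y_j,\xi_j)$, let
$$
G_jg(x)=e^{i\theta_j+i\xi_j\cdot(x-y_j)}g(x-y_j),\qquad Q_j=G_jW_{\lambda_j}.
$$
For bounded $\xi_j$, H\"older's and Sobolev's inequalities give
\begin{equation}\label{embed}
\|G_j^{-1}\eta\|_{\cH_-}\les\min\big(\|\nabla\eta\|_2,\|\nabla\eta\|_{14/5}\big),\qquad\|\nabla G_jF\|_{14/9}\les\|F\|_{\cH_+}.
\end{equation}

We say that a solution $u$ has a \emph{$\delta$-decomposition} on $I\subset[1/\delta,\infty)$ if there are $C^1$ functions $\sigma_j(t)$ such that $\eta=u-\sum Q_j$ and $\zeta_j=G_j^{-1}\eta$ satisfy
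\begin{gather}
\la\zeta_j,Z_{\lambda_j}\ra=0\qquad\text{for all }Z\in\cZ,\ 1\leq j\leq K,\label{orth}\\
\|\nabla\eta\|_2+\sum_j\big(|\lambda_j-\lambda_j^0|+|\xi_j-\xi_j^0|+|y_j/t-2\xi_j^0|\big)\leq\delta.\label{small}
\end{gather}

Such decompositions come from the implicit function theorem. The map $\sigma_j\mapsto Q_j$ is $C^1$ into $\dot H^1$ because $xW\in L^2$. The map $\sigma_j\mapsto G_jZ_{\lambda_j}$ is $C^1$ into $L^{14/9}$ because $\la x\ra^{-5}\in L^{14/9}$. Both statements are uniform in $\theta_j$ and $y_j$. At $\eta=0$, the diagonal blocks of the Jacobian of \eqref{orth} are invertible by the remark on \eqref{tangent}, and the other blocks tend to zero as the centers separate.

Consequently, if $u$ is within a small distance $d$ in $\dot H^1$ of a sum of well separated solitons, a locally unique change of size $O(d)$ in the parameters achieves \eqref{orth}. The new parameters depend continuously on $u$. They are $C^1$ along solutions, since $u_t\in C(I;\dot H^{-1})$.

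\subsection{The modulation equations}
Define $m_j=(\omega_j,\nu_j,\mu_j)$ and $\alpha_j$ by
$$
\omega_j=\dot\theta_j-\xi_j\cdot\dot y_j+|\xi_j|^2,\qquad\nu_j=\dot\lambda_j/\lambda_j,\qquad\mu_j=\dot y_j-2\xi_j,\qquad\alpha_j=\dot\xi_j.
$$
Differentiation gives
\begin{equation}\label{frame}
(\partial_t-i\Delta)G_jg=G_j\big[g_t-i\Delta g+i(\omega_j+\alpha_j\cdot x)g-\mu_j\cdot\nabla g\big].
\end{equation}
Applying this to $g=W_{\lambda_j}$, we obtain
\begin{equation}\label{eta}
\eta_t=i\Delta\eta+\sum_kG_k\big[F_k-i\alpha_k\cdot xW_{\lambda_k}\big]+i\cN,
\end{equation}
where
$$
F_k=i\cV_{\lambda_k}\zeta_k+\Phi_{\lambda_k}m_k,\qquad\cN=f(u)-\sum_kf(Q_k)-\sum_kf'(Q_k)\eta.
$$
Let $h(t)=\sum_j\|\zeta_j\|_{\cH_-}$, so that $h\les\delta$, and let $a_j^\pm=\la\zeta_j,(Y_\pm)_{\lambda_j}\ra$. We write $m$, $\alpha$ and $a^\pm$ for the vectors with these components.

\begin{lemma}\label{lem:mod}
For a $\delta$-decomposition with $\delta$ small,
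$$
|m|\les h+t^{-5},\qquad|\alpha|\les h^2+t^{-5},\qquad|\dot a_j^\pm\mp e_0\lambda_j^{-2}a_j^\pm|\les h^2+t^{-5}.
$$
\end{lemma}

\begin{proof}
Insert $\eta=G_j\zeta_j$ in \eqref{eta}, use \eqref{frame}, and pair with $Z_{\lambda_j}$ for $Z\in\cZ'$. By Lemma~\ref{lem:non}, $\cN$ contributes $O(h^2+t^{-5})$.

For $k\neq j$ the centers are at distance $\gtrsim t$. Hence the terms containing $\cV_{\lambda_k}\zeta_k$, $m_k$ and $\alpha_k$ contribute $O(t^{-4}h)$, $O(t^{-4}|m|)$ and $O(t^{-3}|\alpha|)$ respectively.

The terms $\omega_j\zeta_j$ and $\mu_j\cdot\nabla\zeta_j$, and the time derivative of $Z_{\lambda_j}$, contribute $O(h|m|)$. The term $\alpha_j\cdot x\zeta_j$ contributes $O(|\alpha|\,\|\eta\|_{14/5})$. Altogether,
\begin{multline*}
\frac d{dt}\la\zeta_j,Z_{\lambda_j}\ra=\la\zeta_j,\cL_{\lambda_j}(iZ_{\lambda_j})\ra+\la\Phi_{\lambda_j}m_j-i\alpha_j\cdot xW_{\lambda_j},Z_{\lambda_j}\ra\\
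+O\big(h^2+t^{-5}+(h+t^{-4})|m|+\delta|\alpha|\big).
\end{multline*}

For $Z\in\cZ$ the left side is zero and the first term on the right is $O(h)$. The second term is an invertible diagonal matrix applied to $(m_j,\alpha_j)$. Thus $|m|+|\alpha|\les h+t^{-5}$. The rows $Z=i\partial_kW$ determine $\alpha_j$, and in these rows the first term vanishes because $L_+\partial_kW=0$. This gives the bound on $\alpha$. For $Z=Y_\pm$ the second term vanishes, and the first is given by \eqref{Y}.
\end{proof}

\begin{prop}\label{prop:apriori}
There is $\delta>0$ such that every $\delta$-decomposition on $I=[T,T']$ satisfies
$$
\|\eta\|_{X(I)}\les B:=\|\nabla\eta(T')\|_2+|a^-(T)|+T^{-4}.
$$
\end{prop}

\begin{proof}
All time norms are taken on $I$. Duhamel's formula from $T'$ gives
$$
\eta(t)=\eta_0(t)-\sum_k\int_t^{T'}e^{i(t-s)\Delta}G_k(s)F_k(s)\,ds.
$$
Here $\eta_0$ consists of the free wave $e^{i(t-T')\Delta}\eta(T')$ and the contributions of $\cN$ and of the $\alpha_k$. We place $\nabla\cN$ in $L^2L^{14/9}$ by Lemma~\ref{lem:non}. We place the $\alpha_k$ terms in $L^1\dot H^1$ by Lemma~\ref{lem:mod}. Together with \eqref{str} and \eqref{embed}, this gives
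$$
\|\eta_0\|_X\les B+\delta^{\frac15}\|\eta\|_X+\|h\|_{L^2}^2,\qquad\|\eta\|_X\les\|\eta_0\|_X+\|h\|_{L^2}+B.
$$
For small $\delta$ it follows that
\begin{equation}\label{X}
\|\eta\|_X\les B+\|h\|_{L^2}+\|h\|_{L^2}^2,\qquad\|\eta_0\|_X\les B+\delta^{\frac15}\|h\|_{L^2}+\|h\|_{L^2}^2.
\end{equation}

Below, $o(1)$ denotes a quantity that tends to zero with $\delta$. Apply $G_j(t)^{-1}$ to Duhamel's formula and use Lemma~\ref{lem:frames}. Replacing $\lambda_j$ by $\lambda_j^0$ in $F_j$ costs $O(\delta(h+t^{-5}))$ in $\cH_+$, so
$$
\big\|\zeta_j-\cK(i\cV_{\lambda_j^0}\zeta_j+\Phi_{\lambda_j^0}m_j)\big\|_{L^2\cH_-}\les\|\eta_0\|_X+o(1)\|h\|_{L^2}+B.
$$
By \eqref{orth}, $\la\zeta_j,Z_{\lambda_j^0}\ra=O(\delta h)$ for $Z\in\cZ$. For $Z=Y_\pm$ this pairing is $a_j^\pm+O(\delta h)$. Integrating the equation for $a^+$ backward from $T'$, and that for $a^-$ forward from $T$, gives
$$\|a^\pm\|_{L^2}\les B+\delta\|h\|_{L^2}.$$

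Now apply Proposition~\ref{prop:half} for each $j$. Choose $\kappa$ so small that $K\kappa\|m\|_{L^2}\leq\frac12\|h\|_{L^2}+B$, which is possible by Lemma~\ref{lem:mod}. Then choose $\delta$ small. We obtain
$$\|h\|_{L^2}\les B+\|h\|_{L^2}^2.$$
This holds with any left endpoint in $[T,T']$, and $B\les\delta$ for each of them. Since $\|h\|_{L^2([t,T'])}$ is continuous in $t$ and vanishes at $t=T'$, we conclude that $\|h\|_{L^2}\les B$. The proposition follows from \eqref{X}.
\end{proof}

\subsection{The rate of convergence}

\begin{proof}[Proof of Theorem~\ref{thm:rate}, part (\ref{part1})]
Take for $\lambda_j^0,\xi_j^0$ the parameters in Definition~\ref{def:multi}. For large times $u$ has a $\delta$-decomposition, and the left side of \eqref{small} tends to zero. Let $A(t)=\|\eta\|_{X([t,\infty))}$. Letting $T'\to\infty$ in Proposition~\ref{prop:apriori} gives
$$A(t)\les|a^-(t)|+t^{-4},$$
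so $A(t)\to0$. Integrating the equation for $a^-$ over $[t/2,t]$ gives
$$|a^-(t)|\les e^{-ct}+A(t/2)^2+t^{-5}.$$
Hence $A(t)\leq2^{-5}A(t/2)+Ct^{-4}$ for large $t$, and so $A(t)\les t^{-4}$.

By Lemma~\ref{lem:mod} and the Cauchy--Schwarz inequality on dyadic intervals,
\begin{equation}\label{param}
\int_t^\infty|m|\,ds\les t^{-\frac72},\qquad\int_t^\infty|\alpha|\,ds\les t^{-4}.
\end{equation}
Thus $\lambda_j-\lambda_j^0=O(t^{-7/2})$ and $\xi_j-\xi_j^0=O(t^{-4})$. We have
$$\dot y_j=2\xi_j+\mu_j,\qquad\dot\theta_j=|\xi_j|^2+\xi_j\cdot\mu_j+\omega_j.$$
So $y_j-2\xi_j^0t$ and $\theta_j-|\xi_j^0|^2t$ converge at the rate $t^{-3}$. The limits define solitary waves $S_j$ with $\|Q_j-S_j\|_{\dot H^1}\les t^{-3}$. This proves the first bound in \eqref{rates}.

For the other two, let $S=\sum S_j$. Let $\varrho(t,x)$ be the minimum over $j$ of $\la x-x_j(t)\ra$, where $x_j(t)$ is the center of $S_j$. We use the elementary inequality
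\begin{equation}\label{elem}
|f(a+b)-f(a)-f(b)|\les|a|^{\frac45}|b|,\qquad a,b\in\mathbb C.
\end{equation}
It shows that, for $t\geq0$,
\begin{equation}\label{E}
E:=f(S)-\sum_jf(S_j)\qquad\text{satisfies}\qquad|E|\les\varrho^{-4}(\la t\ra+\varrho)^{-5}.
\end{equation}
It also shows that $\eps_t=i\Delta\eps+if(\eps)+iF$ with $|F|\les\varrho^{-4}|\eps|+|E|$. Since $\la x\ra\les\la t\ra+\varrho$ and $\|\eps\|_{14/5}\les\la t\ra^{-3}$, we get
$$\|F\|_2\les\la t\ra^{-3},\qquad\|\la x\ra F\|_2\les\la t\ra^{-2}.$$

We now use the localized mass, as in \cite{KM}. If $w$ is real, smooth and compactly supported, then $f(\eps)$ does not contribute to the derivative of $\|w\eps\|_2^2$, and
$$
\Big|\frac d{dt}\|w\eps\|_2\Big|\leq2\|\nabla w\|_\infty\|\nabla\eps\|_2+\|wF\|_2.
$$
Also $\|w\eps(t)\|_2\to0$ as $t\to\infty$, by Hardy's inequality. Integrate from infinity with $w=\chi(x/M)$ and with $w=\la x\ra\chi(x/M)$, where $\chi$ is a smooth cut-off equal to one near the origin. Letting $M\to\infty$ completes the proof.
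\end{proof}

\section{The tail of a multi-soliton: the leading term}\label{sec:tail}

Fix orthogonal unit vectors $e,e'\in\R^7$. For small $b>0$ choose $\varphi\in C_c^\infty$ with
$$
\varphi\geq0,\qquad\int\varphi\,dz=1,\qquad\operatorname{supp}\varphi\subset\{z:|z-e-be'|\leq b/2\},
$$
and let $\varphi^R(x)=\varphi(x/R)$. The support of $\varphi$ is close to the line $\R e$ but does not meet it.

\begin{prop}\label{prop:tail}
Let $S_j$ be solitary waves with parameters $\gamma_j,\lambda_j,y_j,\xi_j$ as in \eqref{soliton}, with distinct $\xi_j$. Let $u$ be a solution on $[0,\infty)$ such that $\eps=u-\sum S_j$ satisfies \eqref{rates}. If some $\xi_j$ is zero, let $\gamma$ be the phase of that soliton, and otherwise let $\gamma=0$. Then for all small $b$ there is $P(b)\geq0$ such that
$$
\limsup_{R\to\infty}\Big|R\int\eps(0,x)\varphi^R(x)\,dx+ie^{i\gamma}P(b)\Big|\leq C,
$$
with $C$ independent of $b$. If one $\xi_j$ is zero and another is a positive multiple of $e$, then $P(b)\gtrsim b^{-3}$.
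\end{prop}

For $b$ small, the support of $\varphi$ misses each ray $\{2\xi_js:s\geq0\}$. Hence, for fixed $b$ and large $R$,
\begin{equation}\label{far}
\varrho(t,x)\gtrsim_bR\qquad\text{for all }t\geq0,\ x\in\operatorname{supp}\varphi^R.
\end{equation}
We first discard everything except the interaction term $E$ of \eqref{E}.

\begin{lemma}\label{lem:reduce}
For fixed small $b$, as $R\to\infty$,
$$
\int\eps(0,x)\varphi^R(x)\,dx=-i\int_0^\infty\!\!\int E(t,x)\varphi^R(x)\,dx\,dt+O(R^{-\frac{11}{10}}).
$$
\end{lemma}

\begin{proof}
Constants here may depend on $b$. Let $\phi(t)=e^{it\Delta}\varphi^R$. Since $\|\eps(t)\|_2\to0$, Duhamel's formula gives
$$
\int\eps(0)\varphi^R\,dx=-i\int_0^\infty\!\!\int\big[E+f(S+\eps)-f(S)\big]\,\bar\phi\,dx\,dt.
$$
Note that $|f(S+\eps)-f(S)|\les|\eps|^{9/5}+\varrho^{-4}|\eps|$.

The norms $\|e^{is\Delta}\varphi\|_p$ and $\|e^{is\Delta}\Delta\varphi\|_p$ are bounded in $s$ for $2\leq p\leq\infty$. By scaling,
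$$\|\phi(t)-\varphi^R\|_p\les R^{7/p}\min(1,tR^{-2}).$$
By \eqref{rates} and \eqref{E}, $\|E\|_1+\|\varrho^{-4}\eps\|_1\les\la t\ra^{-2}$. Replacing $\phi$ by $\varphi^R$ therefore produces an error bounded by
$$
\int_0^\infty\la t\ra^{-2}\min(1,tR^{-2})\,dt+\int_0^\infty\|\eps\|_2^{\frac95}\,R^{\frac7{10}}\,tR^{-2}\,dt\les R^{-\frac{13}{10}}.
$$

On the support of $\varphi^R$ we have $|x|\approx R$, so the $L^2$ norm of $\eps(t)$ there is $O(\min(R^{-1}\la t\ra^{-1},\la t\ra^{-2}))$. By \eqref{far}, the $L^2$ norm of $\varrho^{-4}$ there is $O(R^{-1/2})$. Thus
$$
\int_0^\infty\!\!\int\varrho^{-4}|\eps|\varphi^R\,dx\,dt\les R^{-\frac32}\log R.
$$
Finally, H\"older's inequality with exponents $\frac{10}9$ and $10$ gives
\begin{equation}\label{junk}
\int_0^\infty\!\!\int|\eps|^{\frac95}\varphi^R\,dx\,dt\les\int_0^\infty\big(R^{-1}\la t\ra^{-1}\big)^{\frac95}R^{\frac7{10}}\,dt\les R^{-\frac{11}{10}}.
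\end{equation}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tail}]
Substitute $x=Rz$ and $t=Rs$. Then $R^5S_j(Rs,Rz)=U_j:=B_j^Re^{i\vartheta_j}$, where
$$
\vartheta_j=\gamma_j+R(\xi_j\cdot z-|\xi_j|^2s),\qquad B_j^R=\frac{35^{5/4}\lambda_j^{5/2}}{\big(\lambda_j^2R^{-2}+|z-2\xi_js-y_j/R|^2\big)^{5/2}}.
$$
For fixed $b$, uniformly in $s\geq0$ and $z\in\operatorname{supp}\varphi$, the ratio of $B_j^R$ to
$$B_j=35^{5/4}\lambda_j^{5/2}|z-2\xi_js|^{-5}$$
tends to one. Since $f$ is homogeneous of degree $\frac95$,
\begin{equation}\label{scaled}
R\int_0^\infty\!\!\int E\varphi^R\,dx\,dt=\int_0^\infty\!\!\int\Big[f\Big(\sum_jU_j\Big)-\sum_jf(U_j)\Big]\varphi(z)\,dz\,ds.
\end{equation}
In what follows $R$ is large depending on $b$, and the implicit constants are independent of $b$.

Let $J$ be the set of $k$ for which $\xi_k$ is a positive multiple of $e$. The times $s_k=1/(2|\xi_k|)$, $k\in J$, are distinct. Fix disjoint compact intervals $I_k\subset(0,\infty)$ centered at them. For small $b$ and $z\in\operatorname{supp}\varphi$ we have
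$$|z-2\xi_js|\gtrsim1+|\xi_j|s\qquad\text{unless }j\in J\text{ and }s\in I_j.$$
At most one $\xi_j$ is zero. So by \eqref{elem}, the bracket in \eqref{scaled} is $O(\la s\ra^{-4})$ outside the intervals $I_k$, and this region contributes $O(1)$.

For $s\in I_k$, all $U_l$ with $l\neq k$ are $O(1)$. We use $|f(a+w)-f(a)-f'(a)w|\les|w|^{9/5}$ with $a=U_k$. The bracket is then equal to
$$
\sum_{l\neq k}(B_k^R)^{\frac45}B_l^R\Big(\frac75e^{i\vartheta_l}+\frac25e^{i(2\vartheta_k-\vartheta_l)}\Big)+O(1).
$$
The phase $2\vartheta_k-\vartheta_l$ is never constant in $(s,z)$. Indeed, $\xi_l=2\xi_k$ and $|\xi_l|^2=2|\xi_k|^2$ would force $\xi_k=0$. The phase $\vartheta_l$ is constant only when $\xi_l=0$, and then it equals $\gamma$.

By the Riemann--Lebesgue lemma, every term with a nonconstant phase contributes $o(1)$ as $R\to\infty$. Hence \eqref{scaled} equals $e^{i\gamma}P(b)+O(1)+o(1)$. Here $P(b)=0$ if no soliton is at rest, and if $\xi_l=0$,
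$$
P(b)=\frac75\sum_{k\in J}\int_{I_k}\!\int B_k^{\frac45}B_l\,\varphi\,dz\,ds\geq0.
$$
In the latter case $B_l\approx1$ on the support of $\varphi$, and $B_k^{4/5}\gtrsim b^{-4}$ there when $|s-s_k|\leq b$. So $P(b)\gtrsim b^{-3}$ if $J$ is not empty. Lemma~\ref{lem:reduce} completes the proof.
\end{proof}

The main theorem follows by comparing the two time directions.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose $u$ is a $K$-soliton at $+\infty$ with $K\geq2$, and a multi-soliton at $-\infty$. By part (\ref{part1}) of Theorem~\ref{thm:rate}, there are sums of solitary waves $S^\pm$ such that $\eps^\pm=u-S^\pm$ satisfies \eqref{rates} for $\pm t\geq0$.

In particular $u(t)\in H^1$, so we may apply a Galilean transformation. It maps solitary waves to solitary waves and preserves \eqref{rates}. We may thus assume that the first soliton of $S^+$ is at rest. Let $\gamma$ be its phase, and let $e$ be the direction in which the second soliton moves.

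Apply Proposition~\ref{prop:tail} to $u(t)$ and to $\overline{u(-t)}$, with the same $\varphi$. For $R$ large depending on $b$,
\begin{equation}\label{both}
R\int\eps^+(0)\varphi^R=-ie^{i\gamma}P^+(b)+O(1),\qquad R\int\eps^-(0)\varphi^R=ie^{i\gamma^-}P^-(b)+O(1).
\end{equation}
Here $P^+(b)\gtrsim b^{-3}$, $P^-(b)\geq0$, and the error terms are bounded independently of $b$. The number $\gamma^-$ is the phase of the soliton at rest in $S^-$, if there is one.

On the other hand, $\eps^+(0)-\eps^-(0)=S^-(0)-S^+(0)$. If $S_j$ has nonzero velocity, repeated integration by parts gives $\int S_j(0)\varphi^R=O(R^{-2})$. If $S_j$ is at rest with phase $\gamma_j$, then $e^{-i\gamma_j}\int S_j(0)\varphi^R$ is real, and is asymptotic to $cR^2$ with $c>0$.

By \eqref{both}, $\int(S^-(0)-S^+(0))\varphi^R\to0$ for fixed $b$. So $S^-$ must contain a soliton at rest, and $e^{i\gamma^-}=e^{i\gamma}$. It follows that
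$$
R\operatorname{Im}\Big(e^{-i\gamma}\int\big(\eps^+(0)-\eps^-(0)\big)\varphi^R\,dx\Big)\longrightarrow0\qquad\text{as }R\to\infty.
$$
By \eqref{both}, the left side equals $-P^+(b)-P^-(b)+O(1)$. For small $b$ this is a contradiction.
\end{proof}

\section{Spectral characterization}\label{sec:spec}

The absence of nonzero embedded eigenvalues is due to Kim \cite{Ki}, in every dimension $n\geq3$. For completeness we give a short proof of the case we need. It follows the sign of the decaying solution inward from infinity, a type of argument also used by Li and Yang \cite{LY}.

\begin{lemma}\label{lem:emb}
If $\tau\in\R\setminus\{0\}$ and $v_1,v_2\in L^2$ satisfy $L_+v_1=\tau v_2$ and $L_-v_2=\tau v_1$, then $v_1=v_2=0$.
\end{lemma}

\begin{proof}
The functions $v_j$ are smooth. We may take them real and $\tau>0$. Project onto a spherical harmonic of degree $\ell$, keep the names $v_j(r)$ for the radial profiles, and suppose they are not both zero.

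The functions $r^3v_j$ and their derivatives solve a first order system. Its matrix is an $O(r^{-2})$ perturbation of a constant matrix with eigenvalues $\pm\sqrt\tau$ and $\pm i\sqrt\tau$. By Levinson's theorem \cite[Chapter 3, Theorem 8.1]{CL}, every square integrable solution is a multiple of the one associated with $-\sqrt\tau$. After normalization, and using the equations for the higher derivatives, we have as $r\to\infty$
\begin{equation}\label{lev}
(-\partial_r)^jv_2\sim\tau^{j/2}r^{-3}e^{-\sqrt\tau r},\qquad(-\partial_r)^jv_1\sim-\tau^{j/2}r^{-3}e^{-\sqrt\tau r},\qquad0\leq j\leq3.
\end{equation}

Let $\ell\geq1$. The function $\phi=-\partial_rW$ is positive, and in this sector $L_\pm\phi=c_\pm\phi$ with
$$c_+=(\ell(\ell+5)-6)r^{-2}\geq0,\qquad c_-=c_++28q.$$
Write $v_1=-\phi g_1$, $v_2=\phi g_2$ and $p=r^6\phi^2$. Then
$$
(pg_1')'=p(c_+g_1+\tau g_2),\qquad(pg_2')'=p(c_-g_2+\tau g_1).
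$$
By \eqref{lev}, the four functions $g_j$ and $-pg_j'$ are positive for large $r$. By the equations they increase as $r$ decreases, so they stay positive. But $-pg_2'=r^6(v_2\phi'-v_2'\phi)$ tends to zero as $r\to0$, a contradiction.

Let $\ell=0$. Use the variable $s=\frac{1-r^2}{1+r^2}\in(-1,1]$, and put
$$k=(1+s)^2=4q,\qquad D=(1-s^2)\partial_s^2-7s\partial_s.$$
Then $L_-(Wg)=-Wk\,Dg$ and $L_+(Wg)=-Wk(D+7)g$. With $v_2=Wg$ and $U=kDg$, the system becomes $k(D+7)U=\tau^2g$. Let primes now denote $\partial_s$, and define
$$
z=kg',\qquad w=z',\qquad y=(1-s^2)w'-(1+6s)w.
$$
Then $U=(1-s^2)z'-(2+5s)z$, and expanding both sides shows that
$$(D+7)U=(1-s^2)y'-(1+8s)y-14z.$$
With $p=(1-s)^{7/2}(1+s)^{5/2}$ we arrive at
$$
g'=\frac zk,\qquad z'=w,\qquad(pw)'=\frac{py}{1-s^2},\qquad\big((1-s^2)py\big)'=p\Big(\frac{\tau^2g}k+14z\Big).
$$
Since $\partial_s=-(rk)^{-1}\partial_r$, \eqref{lev} shows that $g,z,w,y$ are all positive near $s=-1$. Hence $g$, $z$, $pw$ and $(1-s^2)py$ are positive and increasing on $(-1,1)$. But $v_2$ is smooth and radial, so $g$ is smooth up to $s=1$, and $pw\to0$ there. This is a contradiction.
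\end{proof}

\begin{lemma}\label{lem:coer}
There are $c,C>0$ such that, for $\zeta\in\dot H^1$,
$$c\|\nabla\zeta\|_2^2\leq\la\cL\zeta,\zeta\ra+C\sum_{Z\in\cZ'}\la\zeta,Z\ra^2.$$
\end{lemma}

\begin{proof}
Write $iY_+=g_1+ig_2$ with $g_j$ real. Then \eqref{Y} says that $L_+g_1=e_0g_2$ and $L_-g_2=-e_0g_1$. In particular $g_2\notin\ker L_-$, and
$$\la\cL(iY_\pm),iY_\pm\ra=0,\qquad\la\cL(iY_+),iY_-\ra=-2\la L_-g_2,g_2\ra\neq0.$$
So the form has signature $(1,1)$ on the span of $iY_\pm$. The orthogonal complement of this span with respect to the form is $\{\zeta:\la\zeta,Y_\pm\ra=0\}$. As $\cL$ has Morse index one, the form is nonnegative on this complement and vanishes there only on $\ker\cL$. No nonzero element of $\ker\cL$ is orthogonal to $\cZ$.

The form is thus positive on the nonzero functions orthogonal to $\cZ'$. It is a compact perturbation of $\|\nabla\zeta\|_2^2$, so the inequality follows by weak compactness.
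\end{proof}

\subsection{Construction of multi-solitons}
We now show that the hypothesis of Theorem~\ref{thm:main} can be met for all parameters. The modes $a^-$ grow backward in time, and we control them with the topological argument of \cite{CMM}.

\begin{proof}[Proof of Theorem~\ref{thm:rate}, part (\ref{part2})]
Let $\lambda_j^0,\xi_j^0$ be the parameters of $S_j$, and take $\delta$ as in Proposition~\ref{prop:apriori}. Let $T_0$ be large and $T'>T_0$. Choose $\sigma_j(T')$ so that $Q_j(T')=S_j(T')$.

The set $\cZ\cup\{Y_-\}$ is linearly independent, by the remarks on \eqref{tangent}. So for $T_0$ large the functions $G_j(T')Z_{\lambda_j^0}$, with $Z$ in this set, have a uniformly invertible Gram matrix. For $\beta\in\R^K$ with $|\beta|\leq(T')^{-4}$, let $\eta(T')$ be the real linear combination of these functions for which \eqref{orth} holds and $a^-(T')=\beta$. Then $\|\nabla\eta(T')\|_2\les|\beta|$. Solve \eqref{nls} backward from $\sum S_j(T')+\eta(T')$.

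Let $T(\beta)$ be the infimum of those $T\geq T_0$ such that, on $[T,T']$, the solution exists, has a $\delta$-decomposition with the above final values, and satisfies $|a^-(t)|\leq t^{-4}$. For $T(\beta)<t\leq T'$, Proposition~\ref{prop:apriori} gives $\|\eta\|_{X([t,T'])}\les t^{-4}$. Then \eqref{param} holds with upper limit $T'$. Integrating from $T'$, we find that the parameters are within $O(t^{-3})$ of those of $S_j(t)$, and
\begin{equation}\label{unif}
\Big\|u(t)-\sum S_j(t)\Big\|_{\dot H^1}\les t^{-3}.
\end{equation}
The constants do not depend on $T_0$, $T'$ or $\beta$.

If $T_0$ is large, these bounds improve \eqref{small} strictly, and the $X$ bound lets the solution continue past $T(\beta)$. Hence $T(\beta)>T_0$ implies that $t^4|a^-(t)|=1$ at $t=T(\beta)$. At any time in $[T(\beta),T']$ at which this equality holds, Lemma~\ref{lem:mod} gives
$$
\frac d{dt}\big(t^8|a^-|^2\big)\leq-2e_0\min_j\lambda_j^{-2}+O(t^{-1})<0.
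$$
Suppose $T(\beta)>T_0$ for every $\beta$. By this transversality, $T(\beta)$ is continuous, and it equals $T'$ when $|\beta|=(T')^{-4}$. Then
$$\beta\mapsto(T(\beta)/T')^4\,a^-(T(\beta))$$
is a retraction of a ball onto its boundary, which is impossible. So $T(\beta)=T_0$ for some $\beta$.

Let $T'\to\infty$ along a sequence. The resulting solutions are bounded in $X(I)$ for each compact $I\subset[T_0,\infty)$, and their time derivatives are bounded in $\dot H^{-1}$. A subsequence converges in $C(I;L^2_{\rm loc})$ for each $I$, and weakly in $\dot H^1$ at each time. The limit $u$ lies in $X(I)$, solves \eqref{nls} in the sense of distributions, and satisfies \eqref{unif}. Since $\nabla f(u)\in L^2(I;L^{14/9})$, it is a strong solution by \eqref{str}. The other two bounds in \eqref{rates} follow from \eqref{unif} as in the proof of part (\ref{part1}).
\end{proof}

\section{Integral Estimates}\label{sec:int}

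\begin{lemma}\label{lem:prop}
Let $G,G'$ be operators of the form $G_j$, with $\xi_j$ in a bounded set. Then
\begin{equation}\label{decay}
\big\|\la x\ra^{-\frac65}G^{-1}e^{it\Delta}G'\la x\ra^{-\frac65}\big\|_{H^1\to H^1}\les\la t\ra^{-\frac98}.
\end{equation}
The resolvents $R_0(\tau\pm i0)$ map $\cH_+$ into $\la x\ra^{6/5}H^1$. As operators from $\cH_+$ to $\cH_-$ they are compact, norm continuous in $\tau\in\R$, and tend to zero as $|\tau|\to\infty$.
\end{lemma}

\begin{proof}
The operators $G,G'$ and their inverses are uniformly bounded on $W^{1,p}$, which settles $|t|\leq1$. For $|t|\geq1$, use $\|e^{it\Delta}\|_{p'\to p}\les|t|^{-9/8}$ with $\frac12-\frac1p=\frac9{56}$, together with $\la x\ra^{-6/5}\in L^{56/9}$. This proves \eqref{decay}.

The weights in $\cH_\pm$ are stronger than those in \eqref{decay}. Therefore inserting $\chi(x/M)$ on both sides changes $G^{-1}e^{it\Delta}G':\cH_+\to\cH_-$ by at most $CM^{-1/20}\la t\ra^{-9/8}$ in norm. For $t\neq0$ the truncated operator has a smooth kernel with compact support. So $e^{it\Delta}:\cH_+\to\cH_-$ is compact and norm continuous for $t\neq0$, and it is integrable in $t$. The resolvents are its Fourier transforms over the two half-lines, up to constants. The remaining claims follow by dominated convergence and the Riemann--Lebesgue lemma.
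\end{proof}

The next lemma treats the moving frames as a perturbation in norm, an idea of Beceanu \cite{Be}. It also decouples the solitons, in the spirit of \cite{RSS}.

\begin{lemma}\label{lem:frames}
For a $\delta$-decomposition on $I=[T,T']$, let
$$
\cK_{jk}F(t)=-\int_t^{T'}G_j(t)^{-1}e^{i(t-s)\Delta}G_k(s)F(s)\,ds.
$$
As operators from $L^2(I;\cH_+)$ to $L^2(I;\cH_-)$, both $\cK_{jj}-\cK$ and $\cK_{jk}$, $j\neq k$, tend to zero in norm as $\delta\to0$. The convergence is uniform in $I$ and in the decomposition.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:prop} and Schur's test, we may insert $\chi(x/M)$ on both sides, and delete any subset of $\{s-t\leq1/M\}\cup\{s-t\geq M\}$ from the domain of integration. The error tends to zero as $M\to\infty$, uniformly in $\delta$. Fix $M$. By Lemma~\ref{lem:mod},
$$\dot y_j=2\xi_j^0+O(\delta),\qquad\dot\theta_j=|\xi_j^0|^2+O(\delta).$$

Let $j=k$, and let $k_t$ be the convolution kernel of $e^{it\Delta}$. The operator in the integrand has kernel
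$$
e^{i(\theta_j(s)-\theta_j(t))}e^{-i\xi_j(t)\cdot x+i\xi_j(s)\cdot x'}\,k_{t-s}\big(x-x'+y_j(t)-y_j(s)\big).
$$
If the $O(\delta)$ errors are dropped, this equals $k_{t-s}(x-x')$ by Galilean invariance. For $1/M\leq s-t\leq M$ and $|x|,|x'|\les M$, the difference and its gradient in $x$ are therefore $O_M(\delta)$. Schur's test gives the claim.

Let $j\neq k$. Divide $I$ into intervals of length at most $1/M$, all but one of equal length. Keep only the blocks $J\times J'$ with $J'$ to the right of $J$ and at distance at most $M$ from it. These lie on $O(M^2)$ diagonals, so it suffices to show that the norm of each block tends to zero uniformly.

Take the left endpoint $t_J$ of $J$ as the origin of time. For $|t|\leq2M$ the centers move by $O(M)$. Let $\Omega$ be a ball of radius $CM$ about the origin, and consider
$$\mathcal T:H^1\to L^2([-2M,2M];H^1(\Omega)),\qquad\mathcal Tg=e^{it\Delta}g.$$
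This operator is compact. Indeed, $e^{it\Delta}g$ is bounded in $L^2H^{3/2}_{\rm loc}$ by local smoothing \cite{CS}, and its time derivative is bounded in $L^\infty H^{-1}$.

Up to factors that are bounded in terms of $M$, the block is $\mathcal T\,\Theta_d\,\mathcal T^*$. Here $\Theta_d$ is translation by $d=y_k(t_J)-y_j(t_J)$, and $|d|\gtrsim1/\delta$. Since $\Theta_d\to0$ weakly as $|d|\to\infty$ and $\mathcal T$ is compact, the norm tends to zero.
\end{proof}

\begin{lemma}\label{lem:non}
For a $\delta$-decomposition with $\delta$ small,
$$
\|\nabla\cN\|_{14/9}\les\delta^{\frac15}\|\nabla\eta\|_{14/5}+t^{-\frac92},\qquad\int|\cN|\la x-y_j\ra^{-6}\,dx\les h^2+t^{-5}.
$$
\end{lemma}

\begin{proof}
Let $\varrho=\min_k\la x-y_k\ra$, and consider the region where the minimum is attained at the index $l$. There
$$|\nabla Q_l|\les|Q_l|\approx\varrho^{-5},\qquad|Q_k|+|\nabla Q_k|\les(t+\varrho)^{-5}\quad(k\neq l).$$
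With $w=\eta+\sum_{k\neq l}Q_k$, we have
$$
\cN=\cN_0+f'(Q_l)\sum_{k\neq l}Q_k-\sum_{k\neq l}\big(f(Q_k)+f'(Q_k)\eta\big),
$$
where $\cN_0=f(Q_l+w)-f(Q_l)-f'(Q_l)w$.

Considering separately $|w|\leq|a|/2$ and $|w|>|a|/2$, one checks that
\begin{gather*}
|f(a+w)-f(a)-f'(a)w|\les|a|^{-\frac15}|w|^2,\qquad|f'(a+w)-f'(a)|\les|w|^{\frac45},\\
|f'(a+w)-f'(a)-f''(a)w|\les|a|^{-\frac25}|w|^{\frac65}.
\end{gather*}
Hence $|\cN_0|\les\varrho|w|^2$ and $|\nabla\cN_0|\les|w|^{4/5}|\nabla w|+\varrho^{-3}|w|^{6/5}$. We also use $|\eta|^{4/5}v\leq v^{4/5}|\eta|+v^{9/5}$ with $v=(t+\varrho)^{-5}$. This gives, on all of $\R^7$,
\begin{align*}
|\cN|&\les\varrho|\eta|^2+(t+\varrho)^{-4}|\eta|+\varrho^{-4}(t+\varrho)^{-5},\\
|\nabla\cN|&\les|\eta|^{\frac45}|\nabla\eta|+\varrho^{-3}|\eta|^{\frac65}+(t+\varrho)^{-4}(|\eta|+|\nabla\eta|)+\varrho^{-4}(t+\varrho)^{-5}.
\end{align*}

Integrating the first bound against $\varrho^{-6}$ gives $O(h^2+t^{-4}h+t^{-5})$, which proves the second claim.

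For the first claim, apply H\"older's inequality to the second bound, using
\begin{gather*}
\|\eta\|_{14/5}\les\delta,\qquad\|\eta\|_{14/3}\les\|\nabla\eta\|_{14/5},\qquad\|\varrho^{-3}\|_{14/5}\les1,\\
\|(t+\varrho)^{-4}\|_{7/3}+\|(t+\varrho)^{-4}\|_{7/2}\les t^{-1}\leq\delta,\qquad\|\varrho^{-4}(t+\varrho)^{-5}\|_{14/9}\les t^{-\frac92}.
\end{gather*}
\end{proof}

\end{document}
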